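\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spl}{\operatorname{Spl}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sN}{{\mathscr N}}
\newcommand{\sT}{{\mathscr T}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sG}{{\mathscr G}}
\newcommand{\sY}{{\mathscr Y}}
\newcommand{\et}{{\text{\'et}}}
\newcommand{\mot}{{\mathrm{mot}}}
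\newcommand{\syn}{{\mathrm{syn}}}
\newcommand{\veff}{\mathrm{SH}(K)^{\mathrm{veff}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{\bf Splitting vector bundles outside the stable range\\ over valuation rings and the algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Murthy's splitting conjecture over base rings that need not contain a field. Let $R$ be a valuation ring, or a Pr\"ufer domain of dimension at most $1$, with algebraically closed fraction field; the ring of all algebraic integers is an example. We show that a vector bundle of rank $r\geq d-1$ on a smooth affine $R$-scheme of relative dimension $d$ splits off a trivial rank $1$ summand if and only if its top Chern class vanishes. There is no restriction on $d$ or on the residue characteristics. We also prove the corank one statement for smooth affine schemes over the Witt vectors of an algebraically closed field.
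\end{abstract}

\setcounter{tocdepth}{1}
\begin{footnotesize}\tableofcontents\end{footnotesize}

\section{Introduction}
Let $X$ be a smooth affine scheme of relative dimension $d$ over a ring $R$, and let $E$ be a vector bundle of rank $r\geq 1$ on $X$. Say that $E$ \emph{splits} if $E\cong E'\oplus\mathcal O_X$ for some $E'$. The top Chern class of a bundle that splits is zero. For which $R$, $d$ and $r$ does the converse hold?

The question has mostly been studied when $R$ is an algebraically closed field. If $r>d$, every bundle splits \cite{Se}. If $r=d$, the converse is a theorem of Murthy \cite{Mu94}, who then raised the case $r=d-1$ \cite[p.~173]{Mu99}. Asok and Fasel named this case Murthy's splitting conjecture, and proved it in characteristic different from $2$ for $d=3$ \cite{AF14} and for $d=4$ \cite[Theorem 2]{AF15}. Asok, Bachmann and Hopkins proved it for all $d$ in characteristic $0$, as a consequence of their $\mathbb P^1$-Freudenthal theorem \cite{ABH}. Later work treats real varieties \cite{AFL} and singular varieties of small dimension \cite{FY}.

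All of these results concern schemes over a field. Morel's description of $\aone$-homotopy sheaves \cite{Mo}, on which the proofs in corank one depend, is not available in mixed characteristic. We show that the splitting criterion holds there nonetheless, and that it is governed by the relative dimension of $X$ rather than its Krull dimension. We write $CH^r(X)$ for the motivic cohomology group $H^{2r}(X,\Z(r))$ recalled in Subsection \ref{ss:mot}. It is the usual Chow group if $X$ is smooth over a field or a Dedekind domain, and it commutes with filtered colimits of rings.

\begin{thmintro}[See Subsection \ref{ss:proofs}]\label{thm:A}
Let $R$ be a valuation ring, or a Pr\"ufer domain of dimension $\leq 1$, whose fraction field is algebraically closed. Let $X$ be a smooth affine $R$-scheme of relative dimension $\leq d$, and let $E$ be a vector bundle of rank $r\geq d-1$ on $X$. Then $E$ splits if and only if $c_r(E)=0$ in $CH^r(X)$.
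\end{thmintro}

When $R$ is a field this is Murthy's conjecture, so the statement contains the theorems of \cite{AF15} and \cite{ABH} just quoted. Our concern is with rings that are not fields. For $R=\overline\Z$ or $R=\mathcal O_{\mathbb C_p}$, the rank of $E$ can be two less than the Krull dimension of $X$. For valuation rings of higher rank, the difference can be arbitrarily large. Limit arguments give the following two consequences.

\begin{corintro}\label{cor:number}
Let $F$ be a number field, let $X$ be a smooth affine $\mathcal O_F$-scheme of relative dimension $\leq d$, and let $E$ have rank $r\geq d-1$. If $c_r(E)=0$, then $E$ splits on $X_{\mathcal O_{F'}}$ for some finite extension $F'/F$.
\end{corintro}

\begin{corintro}\label{cor:v}
Let $S$ be any commutative ring, let $X$ be a smooth affine $S$-scheme of relative dimension $\leq d$, and let $E$ have rank $r\geq d-1$. If $c_r(E)=0$, then $E$ splits on $X_{S'}$ for some finitely presented $v$-cover $S\to S'$ (an $h$-cover, if $S$ is noetherian).
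\end{corintro}

One can avoid enlarging the base by raising the rank. We write $\cd$ for Galois cohomological dimension.

\begin{thmintro}[See Subsection \ref{ss:proofs}]\label{thm:B}
Let $R$ be the integral closure of a Dedekind domain of characteristic $0$ in an algebraic extension of its fraction field. Assume that all residue fields of $R$, including the fraction field, are perfect with $\cd\leq c$. If $X$ is a smooth affine $R$-scheme of relative dimension $\leq d$ and $E$ has rank $r\geq d+c-1$, then $E$ splits if and only if $c_r(E)=0$.
\end{thmintro}

One may take $c=1$ for $R=\Z[\mu_\infty]$, and for $R=W(k)$ with $k$ algebraically closed of characteristic $p$. Thus Murthy's criterion holds in rank $d$ for these schemes, whose Krull dimension is in general $d+1$.

Here is the idea of the proof over a valuation ring $V$ of rank $1$ and mixed characteristic. Choose a null-homotopy $\gamma$ of $c_r(E)$ on $X$. Obstruction theory over fields produces splittings of $E$ that induce $\gamma$, one on the generic fiber and one on the special fiber. The second lifts to the henselization $X^h$ of $X$ along its special fiber, and it remains to compare the two on the generic fiber of $X^h$. That scheme is a limit of smooth affine varieties of dimension $\leq d$ in characteristic $0$. On it, the difference between $\A^r\setminus 0$ and $K(\Z(r),2r-1)$ is, in the relevant range, \'etale cohomology in degrees excluded by Artin's vanishing theorem. This reduces the comparison to a rigidity property of motivic cohomology, which we deduce from results in $p$-adic Hodge theory \cite{AMMN,Bo,BK}. No homotopy sheaf is ever computed over $V$.

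Several ideas are borrowed. The obstruction theory is that of \cite{Mo,AF15}, and the use of divisibility of zero-cycles follows \cite{Mu94,AF15}. That torsion motivic invariants of large weight are \'etale is a principle of Suslin \cite{Su}, developed for motivic spectra in \cite{BEO}. That infinite ramification kills torsion classes supported on a special fiber was exploited in $K$-theory by Nizio\l{} \cite{Ni} and in motivic cohomology by Bouis and Kundu \cite{BK}.

\begin{remintro}
The bound $r\geq d-1$ in Theorem \ref{thm:A} cannot be replaced by $r\geq d-2$: Mohan Kumar constructed stably free, non-free bundles of rank $2$ on smooth affine fourfolds over algebraically closed fields \cite{MK}. The theorem is also not a fiberwise statement, since a bundle of rank $d-1$ over $\overline\Z$ can split on every fiber without splitting (Example \ref{ex:fibers}).
\end{remintro}

\begin{remintro}
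It is natural to expect Theorem \ref{thm:A} for every Pr\"ufer domain with algebraically closed fraction field. We do not prove this. In mixed characteristic our method constructs splittings but does not control homotopies between them, and gluing over a general base seems to need such control.
\end{remintro}

\subsubsection*{Detailed description of contents}
Section \ref{s:prelim} states the results we quote and introduces the spaces of splittings and of null-homotopies. Section \ref{s:stable} shows that, over fields of characteristic $0$ and small cohomological dimension, the first homotopy sheaves of $\A^r\setminus 0$ are stable. Section \ref{s:nearby} proves the rigidity property of motivic cohomology. Section \ref{s:obstruction} proves existence and uniqueness statements for splittings that induce a given null-homotopy. The existence statement is a refinement of Murthy's conjecture over fields; we need it in every characteristic and include a proof. Section \ref{s:base} extends splittings from the generic fiber and proves the results stated above.

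\section{Preliminaries and notation}\label{s:prelim}
Sheaves and cohomology are taken in the Nisnevich topology unless we say otherwise. On a quasi-compact quasi-separated (qcqs) scheme of Krull dimension $n$, this topology has homotopy dimension, hence cohomological dimension, at most $n$ \cite[Theorem 3.18]{CM}. We write $P_n$ for Postnikov truncation. Invariants of smooth affine schemes are extended to cofiltered limits of such schemes by continuity. From now on $r\geq 2$, except in Subsection \ref{ss:proofs}.

\subsection{$\aone$-homotopy theory over a field}\label{ss:morel}
Let $k$ be a perfect field. We use the following facts from \cite{Mo}. The homotopy sheaves $\bpi_i$, $i\geq1$, of a pointed motivic space are strictly $\aone$-invariant whenever they are abelian. Strictly $\aone$-invariant sheaves $\M$ form an abelian category and are unramified. They have Gersten resolutions, in which a point $x$ of codimension $e$ contributes the value at $k(x)$ of the $e$-fold contraction $\M_{-e}$. One has $\operatorname{Hom}(\K^{MW}_e,\M)=\M_{-e}(k)$ for $e\geq1$, and $\bpi_i\Omega^{2n,n}\sY=(\bpi_{i+n}\sY)_{-n}$ for connected $\sY$.

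Write $\sS_r$ for the motivic space $\A^r\setminus 0\simeq S^{2r-1,r}$. It is $(r-2)$-connected, $\bpi_{r-1}\sS_r=\K^{MW}_r$, and over any field $L/k$ an element $g\in GL_r(L)$ acts on it as $\langle\det g\rangle\in GW(L)$. Let $\sF_r$ be the fiber of the fundamental class $\sS_r\to K(\Z(r),2r-1)$. Both $\sS_r$ and $\sF_r$ are connected and simple: they are simply connected if $r\geq3$, and loop spaces if $r=2$, since $\sS_2\simeq SL_2$.

\begin{thm}[{\cite[Theorem 5(1)]{AFH}}]\label{thm:AFH}
If $k$ is not formally real, the fundamental class is a rational $\aone$-weak equivalence. Thus the sheaves $\bpi_i\sF_r$ are torsion, and $(\bpi_i\sS_r)_{-e}$ is torsion for $e>r$.
\end{thm}

\subsection{Motivic cohomology over a base}\label{ss:mot}
Let $\Z(j)^{\mot}$ be the motivic complexes of Bouis \cite{Bo}, and let $\Z(j)$ be their $\aone$-localizations, which are the complexes of \cite{BEM}. These are sheaves on qcqs schemes and commute with filtered colimits of rings. Call a valuation ring \emph{admissible} if it is a field, is a filtered union of discrete valuation rings, or has algebraically closed fraction field. We need the following properties.

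\begin{enumerate}[(M1)]
\item On smooth schemes over a field or a Dedekind domain, $\Z(j)^{\mot}$ is classical motivic cohomology \cite[Theorem A]{BK}. On ind-smooth schemes over an admissible valuation ring, $\Z(j)^{\mot}=\Z(j)$. In the last of the three cases this is the $\aone$-invariance theorem of \cite{BK}, which applies because the ring contains a field or has perfectoid $p$-adic completion. Moreover $H^2(-,\Z(1)^{\mot})=\Pic$.

\item For each prime $\ell$ there is a natural map $\Z/\ell(j)^{\mot}\to\Z/\ell(j)^{\syn}$ to the syntomic cohomology of \cite{BL}. On ind-smooth schemes over a valuation ring it identifies the source with the sheafification of $\tau^{\leq j}\Z/\ell(j)^{\syn}$ \cite[Theorem B]{BK}; over a field in which $\ell$ is invertible, this is the Beilinson--Lichtenbaum theorem \cite{Vo}. Syntomic cohomology is a sheaf and commutes with filtered colimits. It is $R\Gamma_{\et}(-,\mu_\ell^{\otimes j})$ where $\ell$ is invertible. On rings henselian along $\ell$ it depends only on the $\ell$-adic completion, and it satisfies \'etale descent on the associated formal scheme \cite[\S8.4]{BL}.

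\item Let $(A,I)$ be a henselian pair. Then $R\Gamma_{\et}(A,M)\simeq R\Gamma_{\et}(A/I,M)$ for every torsion \'etale sheaf $M$ \cite{Ga}. If $\ell\in I$, the fiber of $\Z/\ell(j)^{\syn}(A)\to\Z/\ell(j)^{\syn}(A/I)$ lies in cohomological degrees $\leq j$ \cite[Theorem 5.2]{AMMN}.

\item Algebraic $K$-theory has a natural filtration, indexed by $j\geq0$, with graded pieces $\Z(j)^{\mot}[2j]$. For a scheme of finite valuative dimension, the connectivity of its $j$-th step tends to infinity with $j$. On $\Z[1/m]$-schemes, the Adams operation $\psi^m$ acts on this filtration of $K[1/m]$, and it is multiplication by $m^j$ on the $j$-th graded piece \cite[Theorem C and \S4]{Bo}.
\end{enumerate}

\subsection{Spaces of splittings}\label{ss:splittings}
Let $E$ be a bundle of rank $r$ on an affine scheme $X$. A \emph{splitting} of $E$ is a section of the affine $X$-scheme
\[
\Spl(E)=\{(x,y)\in E\oplus E^\vee \mid y(x)=1\}.
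\]
For an affine $X$-scheme $U$, put $\sS_E(U)=\operatorname{Hom}_X(U\times\Delta^\bullet,\Spl(E))$, where $\Delta^\bullet$ is the cosimplicial affine space. Thus $\pi_0\sS_E(U)$ is the set of splittings of $E|_U$ modulo chains of homotopies parametrized by $\aone$. This construction commutes with filtered colimits of rings.

\begin{thm}\label{thm:rep}
Suppose $X$ is smooth over a Pr\"ufer domain. Every vector bundle on $X\times\A^n$ is extended from $X$. On smooth affine $X$-schemes, $\sS_E$ agrees with the motivic localization of $\Spl(E)\simeq E\setminus0$; in particular, it is a sheaf.
\end{thm}

The first assertion is \cite[Theorem 1.9]{GuL}. Since $\Spl(E)$ is the fiber over $E$ of the map of stacks $\mathrm{Vect}_{r-1}\to\mathrm{Vect}_r$, the second follows from the first by \cite[Theorem 2.2.4]{AHW}.

Represent $c_r(E)$ by a map $X\to K(\Z(r),2r)$, and let $\sN_E(U)$ be the space of null-homotopies of its restriction to $U$. Then $\sN_E$ is a torsor under $K(\Z(r),2r-1)$, and $\sN_E(X)$ is nonempty exactly when $c_r(E)=0$. The Thom class of $E$, pulled back from a Grassmannian over $\Z$, gives a null-homotopy of $c_r(E)$ on $E\setminus 0$. By $\aone$-invariance of $\Z(r)$ we obtain a map
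\[
\kappa:\sS_E\longrightarrow\sN_E
\]
of presheaves on affine $X$-schemes. For trivial $E$ it is the fundamental class, up to sign.

Given $\gamma\in\sN_E(X)$, let $\sT_\gamma$ be the fiber of $\kappa$ over $\gamma$. Say that a splitting $\sigma$ on $U$ \emph{induces} $\gamma$ if $\kappa(\sigma)=\gamma$ in $\pi_0\sN_E(U)$.

Suppose $X$ is smooth over a perfect field. Classes in $H^{2r-1}(-,\Z(r))$ vanish Zariski locally, because $2r-1>r$. Hence, Zariski locally on $X$, the sheaves $\sS_E$ and $\sT_\gamma$ are equivalent to $\sS_r$ and $\sF_r$. Since these spaces are simple, $\bpi_i\sS_E$ and $\bpi_i\sT_\gamma$ are defined without a base point. The obstruction to lifting a section from $P_{i-1}$ to $P_i$ lies in $H^{i+1}$ with coefficients in the corresponding sheaf $\bpi_i$.

\section{Stabilization over fields of small cohomological dimension}\label{s:stable}
In this section $K$ is a field of characteristic $0$ with $\cd K<\infty$; in particular, $K$ is not formally real. We write $Q=\Omega^\infty\Sigma^\infty$ for $\mathbb P^1$-stabilization. We study the two maps $\sS_r\to Q\sS_r\to K(\Z(r),2r-1)$, starting with the second.

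\subsection{Consequences of the slice filtration}
Let $f_q\one$ be the slice tower of the sphere spectrum. The zeroth slice is $H\Z$. For $q\geq1$, the $q$-th slice is a finite sum of spectra $\Sigma^{b,q}H\Z/n$ with $b\geq q$ and $n\geq1$ \cite[Theorem 8.7]{Le14}. By \cite[Theorem 4]{Le13}, each tower of homotopy sheaves of $(f_q\one)_q$ is pro-zero on smooth schemes of bounded dimension. So the slice tower converges when evaluated on the Thom spectrum of a virtual bundle over a smooth scheme.

We also use the following consequence of (M2). If $Y$ is smooth over a field $L$ of characteristic $0$, then
\begin{equation}\label{eq:BL}
R\Gamma(Y,\Z/n(w))\simeq R\Gamma_{\et}(Y,\mu_n^{\otimes w})\qquad\text{for }w\geq\dim Y+\cd L,
\end{equation}
because all residue fields of \'etale $Y$-schemes have $\cd\leq w$.

\begin{lem}\label{lem:fiber}
Let $Y$ be a smooth $K$-scheme with $\dim Y+\cd K\leq r+1$, and let $E$ have rank $r$. View $\Phi_E=\Sigma^{-1}\Th(E)\wedge f_1\one\in\mathrm{SH}(Y)$ as a presheaf of spectra on affine \'etale $Y$-schemes and their cofiltered limits. Then $\Phi_E$ is the limit of a tower whose $q$-th layer, $q\geq1$, is a finite sum of presheaves
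\[
U\longmapsto R\Gamma_{\et}(U,\mu_n^{\otimes(r+q)})[2r-1+b],\qquad b\geq q.
\]
Moreover $\pi_0\Phi_E(U)=0$ for all such $U$.
\end{lem}

\begin{proof}
For $U$ affine and \'etale over $Y$, the description follows from the slice tower, the Thom isomorphism and \eqref{eq:BL}. By Artin's theorem, $U$ has \'etale cohomological dimension $\leq r+1$. Hence the $q$-th layer has no homotopy below degree $r+q-2\geq1$. The tower therefore stabilizes in each degree, uniformly in $U$, and both assertions pass to limits.
\end{proof}

Let $\veff$ be the category of very effective spectra. It is generated under colimits and extensions by the spectra $\Sigma^\infty Y_+$ with $Y$ smooth.

\begin{lem}\label{lem:veff}
Let $M\in\Sigma^{a,w}\veff$ satisfy $M\otimes\Q=0$. If $L/K$ is finitely generated and $\cd L\leq c\leq w$, then $\bpi_iM(L)=0$ for $i<a-c$.
\end{lem}

\begin{proof}
First let $M=\Sigma^{a,w}\Sigma^\infty Y_+/n$. Choose a normal crossing compactification of $Y$. By purity, $\Sigma^\infty Y_+$ is a finite extension of spectra $\Sigma^{-m}\Th_Z(N)$, where $Z$ is smooth and proper, say of dimension $e$, and $N$ has rank $m$. By duality,
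\[
\bpi_i\bigl(\Sigma^{a-m,w}\Th_Z(N)/n\bigr)(L)=[\Th_{Z_L}(-N-T_Z),\,\Sigma^{a-m-i,w}\one/n].
\]
The slices of $\one/n$ contribute to this group through groups
\[
H^{a-i+b+m+2e}\bigl(Z_L,\Z/n'(w+q+m+e)\bigr),\qquad b\geq q\geq0.
\]
By \eqref{eq:BL} these are \'etale cohomology groups. Their degree exceeds $c+2e$, so they vanish.

In general, put $M'=\Sigma^{-a,-w}M$. By compactness, each map $\Sigma^\infty Y_+\to M'$ is torsion, so it factors through some $\Sigma^\infty Y_+/n$. The sum of all these maps is surjective on $\bpi_0$. An effective spectrum is very effective exactly when its sheaves $\bpi_i$ vanish for $i<0$ \cite[Proposition 4]{Ba}. Hence the cofiber of the sum lies in $\Sigma\,\veff$, and it is again rationally trivial. After repeating this $j$ times, the first case reduces us to a spectrum in $\Sigma^{a+j,w}\veff$. Such a spectrum has $\bpi_i=0$ once $a+j-w>i$.
\end{proof}

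\subsection{The first homotopy sheaves of $\A^r\setminus0$}
Let $O(S^{a,w})$ be the class of pointed motivic spaces generated by the spaces $S^{a,w}\wedge Y_+$ under colimits and cofiber extensions. Its members have $\bpi_i=0$ for $i<a-w$, and their suspension spectra lie in $\Sigma^{a,w}\veff$. We use the following case of the $\mathbb P^1$-Freudenthal theorem.

\begin{thm}[{\cite[Theorem 1]{ABH}}]\label{thm:ABH}
If $\sY\in O(S^{a,w})$ and $w+2\leq a\leq2w$, then the fiber of $\sY\to\Omega^{2,1}\Sigma^{2,1}\sY$ lies in $O(S^{2a-1,2w})$.
\end{thm}

Apply this to $\Sigma^{2n,n}\sY$, and call the fiber $\sG_n(\sY)\in O(S^{2a+4n-1,2w+2n})$. The $n$-th transition map of $Q\sY=\colim\Omega^{2n,n}\Sigma^{2n,n}\sY$ has fiber $\Omega^{2n,n}\sG_n(\sY)$, whose homotopy sheaves vanish below degree $2(a-w)+n-1$. Therefore
\begin{equation}\label{eq:range}
\bpi_i\sY\to\bpi_iQ\sY\ \text{ is bijective for }i\leq2(a-w)-2\text{ and onto for }i=2(a-w)-1.
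\end{equation}

\begin{prop}\label{prop:stable}
Let $Y$ be a smooth $K$-scheme with $\dim Y+\cd K\leq r+1$. On the small site of $Y$, the map $\bpi_i\sS_r\to\bpi_iQ\sS_r$ is an isomorphism for $i\leq r+1$ if $r\geq3$, and for $i\leq2$ if $r=2$.
\end{prop}

\begin{proof}
The kernel and cokernel are unramified, so it suffices to evaluate on finitely generated fields $L/K$ with $\cd L\leq r+1$. The maps $\sS_m\to\Omega^{2,1}\sS_{m+1}$ are compatible with fundamental classes. By Theorem \ref{thm:AFH}, they are rational isomorphisms on homotopy sheaves.

Suppose $r\geq3$, and put $\sG_n=\sG_n(\sS_r)\in O(S^{4r+4n-3,\,2r+2n})$. It suffices to show that $(\bpi_{i+n}\sG_n)_{-n}(L)=0$ for all $n\geq0$ and $i\leq r+1$. Put $c=r+1+n$ and $L'=L(t_1,\dots,t_n)$, so that $\cd L'\leq c$. The group in question embeds in $\bpi_j\sG_n(L')$ with $j\leq c$. As $r\geq3$, we have $c\leq4r+4n-8$. So \eqref{eq:range}, applied to $\sG_n$, gives $\bpi_j\sG_n=\bpi_j\Sigma^\infty\sG_n$. The space $\sG_n$ is simply connected with torsion homotopy sheaves. Its reduced homology sheaves are therefore torsion, and $\Sigma^\infty\sG_n\otimes\Q=0$. Finally, $c\leq2r+2n$ and $c<(4r+4n-3)-c$, so Lemma \ref{lem:veff} gives the vanishing.

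Suppose $r=2$. On $\bpi_1$ the map is the identity of $\K^{MW}_2$. Since $\cd L\leq3$, we have $I^4(L)=0$, and $K^{MW}_4(L)=K^M_4(L)$ is divisible \cite{OVV,Vo}.

The inclusion $\sS_2\simeq Sp_2\to Sp$ factors through $Q\sS_2$, because $Sp$ is an infinite $\mathbb P^1$-loop space \cite{PW}. By \cite[Theorem 3]{AF14}, the kernel of $\bpi_2Sp_2\to\bpi_2Sp$ is built from $\mathbf I^4$ and a quotient of $\K^M_4/12$ by a fiber product. It vanishes on $L$, which proves injectivity on $\bpi_2$.

By \eqref{eq:range}, $\bpi_3\Sigma\sS_2\to\bpi_2Q\sS_2$ is onto. The Hopf fiber sequence $\sS_4\simeq SL_2*SL_2\to\Sigma SL_2\to BSL_2$ shows that $\bpi_3\Sigma\sS_2$ is generated by the images of $\bpi_2\sS_2$ and of $\bpi_3\sS_4=\K^{MW}_4$. So the cokernel $\mathbf C$ of $\bpi_2\sS_2\to\bpi_2Q\sS_2$ is a torsion quotient of $\K^{MW}_4$. The quotient map is an element of the torsion group $\mathbf C_{-4}(K)$, so $\mathbf C$ has finite exponent. Hence $\mathbf C(L)=0$.
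\end{proof}

\section{Motivic cohomology along the special fiber}\label{s:nearby}
In this section $V$ is an admissible valuation ring of rank $1$, with fraction field $K$ of characteristic $0$, and $X$ is a smooth affine $V$-scheme of relative dimension $\leq d$. Write $i:X_s\to X$ and $j:X_K\to X$ for the special and generic fibers. We describe how sections are glued along $X_s$, and then prove the rigidity statement that makes the gluing possible.

\subsection{Nearby sections}
If $U$ is affine and \'etale over $X$, let $U^h$ be its henselization along $U_s$, which depends only on $U_s\to X_s$. For a sheaf $\sG$ on the small site of $X$, the sheaf $i^{-1}\sG$ is associated with $U_s\mapsto\sG(U^h)$. For a sheaf $\sG$ of spaces or spectra on the small site of $X_K$, put
\[
\Psi(\sG)=\Gamma(X_s,i^{-1}j_*\sG).
\]
These are the global sections of the sheaf associated with $U_s\mapsto\sG(U^h_K)$. The functor $\Psi$ preserves finite limits.

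\begin{lem}\label{lem:psi}
\begin{enumerate}[i)]
\item For any sheaf of spaces $\sG$ on $X$, one has
\[
\sG(X)\simeq\Gamma(X_s,i^{-1}\sG)\times_{\Psi(\sG)}\sG(X_K).
\]
\item If $\sG$ is a pointed sheaf on $X_K$ that is $n$-connected, with $n\geq\max(d,1)$, then $\Psi(\sG)$ is connected.
\item If $d+\cd K\leq r+1$ and $E$ has rank $r$ on $X_K$, then $\pi_0\Psi(\Phi_E)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part i) is the recollement for the decomposition of $X$ into $X_s$ and $X_K$.

For an abelian sheaf $\M$ on $X_K$ there is a triangle $R\Gamma(X,j_!\M)\to R\Gamma(X_K,\M)\to\Psi(\M)$. Since $\dim X\leq d+1$ and $\dim X_K\leq d$, the complex $\Psi(\M)$ lies in degrees $\leq d$. By induction, $\Psi(P_m\sG)$ is connected for every $m$. Each of $j_*$ and $\Gamma(X_s,-)$ lowers connectivity by at most $d$. So for large $m$, the functor $\Psi$ also sends the fiber of $\sG\to P_m\sG$ to a connected space. This proves ii).

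For a torsion \'etale sheaf $M$ on $X_K$, (M3) gives $R\Gamma_{\et}(U^h_K,M)\simeq R\Gamma_{\et}(U_s,i^*Rj_*M)$, which is a sheaf in $U_s$. By Lemma \ref{lem:fiber}, the presheaf $U_s\mapsto\Phi_E(U^h_K)$ is then a sheaf as well. Thus $\Psi(\Phi_E)=\Phi_E(X^h_K)$, and the same lemma gives iii).
\end{proof}

\subsection{Rigidity}
\begin{prop}\label{prop:rigid}
Suppose $\xi\in H^{2r-1}(X^h,\Z(r))$ restricts to zero on $X_s$. If $r\geq3$, then $\xi$ maps to zero in $H^{2r-1}(X_s,i^{-1}\Z(r))$. If $r=2$, then $\xi=0$.
\end{prop}

\begin{proof}
Consider the presheaf $\mathcal P(U_s)=\fib\bigl(\Z(r)(U^h)\to\Z(r)(U_s)\bigr)$ and its sheafification $\widetilde{\mathcal P}$. The class $\xi$ comes from $D=H^{2r-1}(\mathcal P(X_s))$. By (M1) we may compute with $\Z(r)^{\mot}$.

We first show that $D$ has finite exponent. Write $X^h=\Spec A$ and $X_s=\Spec A/I$; both have finite valuative dimension. By (M4), $D$ is the term of weight $r$ that contributes to $K_1(A,I)$ in the spectral sequence for relative $K$-theory, and only finitely many differentials enter or leave it. As $I$ lies in the radical of $A$, we have $K_1(A,I)=1+I\subset A^\times$ \cite[Lemma III.2.4]{We}. On this group $\psi^m$ acts by $m$.

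Let $m$ be a prime that is invertible in $V$. Since $\psi^m$ acts on $D[1/m]$ by $m^r$, the group $D[1/m]$ has a finite filtration whose quotients are killed by integers $m^r-m^e$ with $e\neq r$. Here $e$ is the weight of the other end of a differential, or $e=1$ for the part that survives. So $D[1/m]$ has finite exponent. Using two such primes $m$ shows that $D$ does too.

Next fix a prime $\ell$, and define $\mathcal P^{\syn}$ in the same way as $\mathcal P$, using $\Z/\ell(r)^{\syn}$. By (M2) and (M3), $\mathcal P^{\syn}$ is zero if $\ell$ is invertible in $V$. Otherwise it is a sheaf whose values on affine $U_s$ lie in degrees $\leq r$. Consequently, on stalks, restriction to the special fiber is an isomorphism on syntomic cohomology in degrees $>r$. Truncating both complexes at degree $r$ therefore does not change the fiber, and (M2) gives $\widetilde{\mathcal P}/\ell\simeq\mathcal P^{\syn}$. In particular,
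\[
H^q(X_s,\widetilde{\mathcal P}/\ell)=0\qquad\text{for }q>r.
\]
If $r\geq3$, take $q=2r-2$. We find that $H^{2r-1}(X_s,\widetilde{\mathcal P})$ is torsion free, so $D$ maps to zero in it. This proves the first assertion.

Let $r=2$. By (M2), the cofiber of $\Z/\ell(2)\to\Z/\ell(2)^{\syn}$ lies in degrees $\geq3$, both on $X^h$ and on $X_s$. The same then holds for the cofiber of $\mathcal P(X_s)/\ell\to\mathcal P^{\syn}(X_s)$. Hence
\[
D/\ell\subset H^3(\mathcal P(X_s)/\ell)\subset H^3(\mathcal P^{\syn}(X_s))=0.
\]
So $D$ is divisible and of finite exponent, and $D=0$.
\end{proof}

\section{Obstruction theory on the fibers}\label{s:obstruction}
We now compare splittings with null-homotopies of the top Chern class over a field. Existence is proved in all characteristics. Uniqueness is needed only in characteristic $0$.

\subsection{The top obstruction group}
\begin{lem}\label{lem:top}
Let $Y$ be a smooth affine scheme of dimension $\leq e$ over an algebraically closed field $k$, and let $E$ have rank $r<e$. Then $H^e(Y,\bpi_i\sS_E)=0$ for all $i\geq1$.
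\end{lem}

\begin{proof}
We may assume that $Y$ is connected of dimension $e$. By the Gersten resolution, the group is generated by classes supported at closed points. Fix such a point $x$ and a smooth closed curve $C\subset Y$ through it. The group $\Pic(C)$ is divisible, since $C$ is affine. So $\det E$ is a square on $C$, hence on the henselization of $Y$ along $C$, hence on a Nisnevich neighborhood $U$ of $C$. The group $GL_r$ acts on $\M=\bpi_i\sS_r$ through the determinant modulo squares, as can be checked on fields. Therefore $\bpi_i\sS_E|_U\cong\M$.

A class supported at $x$ is thus an element $\varphi$ of $\M_{-e}(k)=\operatorname{Hom}(\K^{MW}_e,\M)$. It has finite order by Theorem \ref{thm:AFH}. Its image in $H^e_C(Y,\bpi_i\sS_E)=H^e_C(U,\M)$ lies in the image of
\[
\varphi_*:H^e_C(U,\K^{MW}_e)\longrightarrow H^e_C(U,\M).
\]
Because $GW(k)=\Z$, the Gersten complex identifies the source with $\Pic(C)$. A homomorphism of finite order out of a divisible group is zero.
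\end{proof}

\subsection{Existence of splittings}
\begin{prop}\label{prop:exist}
Let $k$ be a perfect field, let $Y$ be a smooth affine $k$-scheme with $\dim Y+\cd k\leq r+1$, and let $E$ have rank $r$. Every $\gamma\in\sN_E(Y)$ is induced by a splitting.
\end{prop}

\begin{proof}
We first lift the image of $\gamma$ along $P_{r-1}\sS_E\to P_{r-1}\sN_E$. On the only nonzero homotopy sheaf, this map is the surjection $\K^{MW}_r(\det E)\to\K^M_r$. Its kernel maps onto $\mathbf I^{r+1}(\det E)$, bijectively after $r$-fold contraction. So the obstruction lies in $H^r(Y,\mathbf I^{r+1}(\det E))$. We show that this group is zero.

If $\operatorname{char}k\neq2$, the sheaves $\mathcal H^q=\mathcal H^q_{\et}(\Z/2)$ and $\mathbf I^q$ vanish on $Y$ for $q>r+1$, and $\mathbf I^{r+1}(\det E)=\mathcal H^{r+1}$ \cite{OVV}. Also $H^p(Y,\mathcal H^q)=0$ for $p>q$. So no differential of the Bloch--Ogus spectral sequence enters or leaves $H^r(Y,\mathcal H^{r+1})$. This group is thus a subquotient of $H^{2r+1}_{\et}(Y,\Z/2)$, which is zero by Artin's theorem.

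If $\operatorname{char}k=2$, then $\mathbf I^q$ vanishes on $Y$ for $q>\dim Y$, since $k$ is perfect \cite{Ka}. We may therefore assume that $Y$ is connected of dimension $e=r+1$, so that $k$ is algebraically closed. Then $\mathbf I^e(\det E)=\Omega^e_{\log}=\Z/2(e)[e]$ by \cite{Ka,GeL}. By \cite[Theorem 3.1]{Ge}, the cohomology of this complex on $Y$ agrees with its \'etale cohomology. The \'etale cohomology of a $2$-torsion sheaf on an affine $\mathbb F_2$-scheme vanishes in degrees $\geq2$, so the group is zero in this case too.

We now have a section of $P_{r-1}\sS_E$. The only possible obstruction to lifting it to $\sS_E$ lies in $H^{r+1}(Y,\bpi_r\sS_E)$. This group is zero if $\dim Y\leq r$. Otherwise $k$ is algebraically closed, and it is zero by Lemma \ref{lem:top}. By Theorem \ref{thm:rep} we obtain a splitting $\sigma$. The difference $\kappa(\sigma)-\gamma\in H^{2r-1}(Y,\Z(r))$ maps to zero in $H^{r-1}(Y,\K^M_r)$. The map between these two groups is an isomorphism, so $\sigma$ induces $\gamma$.
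\end{proof}

\subsection{Uniqueness of splittings}
\begin{prop}\label{prop:unique}
Let $K$ have characteristic $0$, and let $Y$ be a smooth affine $K$-scheme of dimension $\leq d$, where $d+\cd K\leq r+1$. Let $E$ have rank $r$ on $Y$. Fix a splitting $\sigma$, and use it to point $\sS_E$ and $\sN_E$.
\begin{enumerate}[i)]
\item If $r=2$, the pointed map $\pi_0\sS_E(Y)\to\pi_0\sN_E(Y)$ has trivial kernel.
\item If $r\geq3$ and $Y=X_K$ as in Section \ref{s:nearby}, the pointed map $\pi_0\Psi(\sS_E)\to\pi_0\Psi(\sN_E)$ has trivial kernel.
\end{enumerate}
\end{prop}

\begin{proof}
The base point identifies $\sN_E$ with $\Omega^\infty\Sigma^{2r-1,r}H\Z$. So $\kappa$ factors through $Q\sS_E$, formed over $Y$. We have $\Sigma^\infty\sS_E=\Sigma^{-1}\Th(E)$, and the map from this spectrum to $\Sigma^{2r-1,r}H\Z$ is the Thom class up to sign. Since $H\Z$ is the zeroth slice of $\one$, we get a fiber sequence
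\[
\Omega^\infty\Phi_E\longrightarrow Q\sS_E\longrightarrow\sN_E.
\]
Locally on $Y$, the pair $(E,\sigma)$ is trivial, so Proposition \ref{prop:stable} applies to $\sS_E\to Q\sS_E$.

Let $\sigma'$ lie in the kernel in ii). By Lemma \ref{lem:psi} iii), it becomes trivial in $\pi_0\Psi(Q\sS_E)$. It is then trivial in $\pi_0\Psi(P_{r+1}Q\sS_E)=\pi_0\Psi(P_{r+1}\sS_E)$. So it comes from the $(r+1)$-connected cover of $\sS_E$, and it is trivial by Lemma \ref{lem:psi} ii).

Let $\sigma'$ lie in the kernel in i). By Lemma \ref{lem:fiber}, it becomes trivial in $Q\sS_E$, hence in $P_2Q\sS_E=P_2\sS_E$. So it comes from $H^3(Y,\bpi_3\sS_E)$. This group is zero if $\dim Y\leq2$. Otherwise $K$ is algebraically closed, and it is zero by Lemma \ref{lem:top}.
\end{proof}

\section{The splitting problem over a base}\label{s:base}
We first extend splittings from the generic fiber over a valuation ring. Separate arguments handle rings that contain a field and rings of rank $1$ and characteristic $0$. The results of the introduction then follow by patching.

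\subsection{Valuation rings containing a field}
\begin{lem}\label{lem:ramify}
Let $Y$ be smooth and affine over an algebraically closed field $k$, and let $(t_1,\dots,t_m):Y\to\A^m$ be a smooth morphism. Let $Y_n$ be obtained from $Y$ by adjoining $n$-th roots of the $t_a$. Suppose $E$ has rank $r$ on $Y$ and $\gamma\in\sN_E(Y)$. Then every section of $\sT_\gamma$ over $\{t_1\cdots t_m\neq0\}$ extends, up to homotopy, to $Y_n$ for some $n$.
\end{lem}

\begin{proof}
Each $Y_n$ is smooth. Let $Z_n\subset Y_n$ be the locus $t_1\cdots t_m=0$, and let $\M=\bpi_i\sT_\gamma$. The obstructions to extending the section lie in the groups $H^{i+1}_{Z_n}(Y_n,\M)$. They are natural in $n$, and their number is bounded in terms of $\dim Y$. It therefore suffices to show that $\colim_nH^q_{Z_n}(Y_n,\M)=0$ for all $q$, where $n$ is ordered by divisibility.

Let $m=1$. The reduced schemes $Z_n$ are all equal to $Z_1$, so it is enough to show that the colimit of the sheaves of cohomology with supports is zero. This is a local question. We may thus assume that $\M=\bpi_i\sF_r$ and, by \'etale excision, that $Y=W\times\aone$ with $t_1$ the projection. The only nonzero sheaf is then $\M_{-1}$, in degree $1$. The $n$-th power map of $\mathbf G_m$ acts on it by its degree in $GW(k)=\Z$, which is $n$. Since $\M$ is torsion by Theorem \ref{thm:AFH}, the colimit is zero.

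For general $m$, allow a separate exponent $n_a$ for each $t_a$, and filter the support by the strata $\{t_a=0,\ t_1\cdots t_{a-1}\neq0\}$. By the case $m=1$, the contribution of the $a$-th stratum dies in the colimit over $n_a$.
\end{proof}

\begin{prop}\label{prop:equal}
Let $V$ be a valuation ring that contains a field and has algebraically closed fraction field $K$. Let $X$ be smooth and affine over $V$, let $E$ have rank $r$, and let $\gamma\in\sN_E(X)$. Every splitting on $X_K$ that induces $\gamma$ is homotopic to the restriction of a splitting on $X$ that induces $\gamma$.
\end{prop}

\begin{proof}
The ring $V$ contains an algebraically closed field $k$. Choose a finitely generated $k$-subalgebra $S_0\subset V$ over which $X$, $E$ and $\gamma$ are defined. After enlarging $S_0$, there is a nonzero $f\in S_0$ such that the splitting is defined, and induces $\gamma$, over $S_0[1/f]$.

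By \cite[Theorem 4.1]{dJ}, there is an alteration $T\to\Spec S_0$ with $T$ smooth on which $\{f=0\}$ is a strict normal crossing divisor. As $K$ is algebraically closed and the alteration is proper, $\Spec V\to\Spec S_0$ lifts to $T$. The lift factors through an affine open $\Spec S\subset T$ on which the divisor is $t_1\cdots t_m=0$, for a smooth map $(t_a):\Spec S\to\A^m$. Apply Lemma \ref{lem:ramify} to $Y=X_S$. By Theorem \ref{thm:rep}, the resulting section on $Y_n$ is given by a splitting. Since $V$ contains $n$-th roots of the $t_a$, we can pull this splitting back to $X$.
\end{proof}

\subsection{Valuation rings of rank one}
\begin{thm}\label{thm:glue}
Let $V$ be an admissible valuation ring of rank $1$ with fraction field $K$ of characteristic $0$. Let $X$ be smooth and affine over $V$ of relative dimension $\leq d$. Let $E$ have rank $r\geq d+\cd K-1$, and let $\gamma\in\sN_E(X)$. Suppose $\sigma_K$ and $\sigma_s$ are splittings on $X_K$ and $X_s$ that induce $\gamma$. Then $E$ has a splitting on $X$ whose restrictions to the two fibers are homotopic to $\sigma_K$ and $\sigma_s$.
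\end{thm}

\begin{proof}
Lift the two components of $\sigma_s$ to sections $x$ and $y$ on $X^h$. Then $y(x)$ is a unit, and rescaling $y$ gives a splitting $\sigma_h$ on $X^h$ that lifts $\sigma_s$. The class
\[
\xi=\kappa(\sigma_h)-\gamma\in H^{2r-1}(X^h,\Z(r))
\]
restricts to zero on $X_s$. We claim that $\sigma_h$ and $\sigma_K$ have the same image in $\pi_0\Psi(\sS_E)$.

If $r\geq3$, Proposition \ref{prop:rigid} shows that $\kappa(\sigma_h)=\gamma$ in $\pi_0\Gamma(X_s,i^{-1}\sN_E)$. Hence $\kappa(\sigma_h)=\kappa(\sigma_K)$ in $\pi_0\Psi(\sN_E)$. Proposition \ref{prop:unique} ii), with base point $\sigma_K$, gives the claim.

If $r=2$, then $\xi=0$ by Proposition \ref{prop:rigid}. So there is an affine \'etale neighborhood $U$ of $X_s$ on which $\sigma_h$ is defined and induces $\gamma$. By Proposition \ref{prop:unique} i), $\sigma_h$ and $\sigma_K$ are homotopic on $U_K$, and the claim follows.

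By Theorem \ref{thm:rep}, $\sS_E$ is a sheaf on $X$. Lemma \ref{lem:psi} i) now gives a point of $\sS_E(X)$ that maps to $\sigma_K$ in $\pi_0\sS_E(X_K)$ and to $\sigma_h$ in $\pi_0\Gamma(X_s,i^{-1}\sS_E)$. This is the required splitting.
\end{proof}

\subsection{Proofs of the main results}\label{ss:proofs}
We pass to valuation rings of higher rank by Milnor patching.

\begin{lem}\label{lem:milnor}
Let $\mathfrak p$ be a prime of a valuation ring $V$, with residue field $k(\mathfrak p)$, and let $E$ be a bundle on a smooth affine $V$-scheme $X$. Suppose $\sigma_1$ and $\sigma_2$ are splittings over $V_{\mathfrak p}$ and $V/\mathfrak p$ that are homotopic over $k(\mathfrak p)$. Then there is a splitting on $X$ whose restrictions are homotopic to $\sigma_1$ and $\sigma_2$.
\end{lem}

\begin{proof}
Write $E_1$, $E_2$ and $E_0$ for the restrictions of $E$ over $V_{\mathfrak p}$, $V/\mathfrak p$ and $k(\mathfrak p)$. The complement of a splitting of $E_0[t]$ is an extended bundle, by Theorem \ref{thm:rep}. Hence there is an automorphism $\alpha$ of $E_0[t]$ with $\alpha(0)=1$ and $\alpha(1)\sigma_1=\sigma_2$.

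The square $V=V_{\mathfrak p}\times_{k(\mathfrak p)}V/\mathfrak p$ is a Milnor square, and it remains one after flat base change. Patching $E_1[t]$ and $E_2[t]$ along $\alpha$ gives a bundle on $X\times\aone$ that restricts to $E$ at $t=0$. By Theorem \ref{thm:rep}, this bundle is isomorphic to $E[t]$, and we may choose the isomorphism to be the identity at $t=0$. This says that $\alpha=\beta_2^{-1}\beta_1$, where $\beta_a$ is an automorphism of $E_a[t]$ with $\beta_a(0)=1$. The splittings $\beta_1(1)\sigma_1$ and $\beta_2(1)\sigma_2$ agree over $k(\mathfrak p)$, so they patch.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
If $E$ splits then $c_r(E)=0$, and the converse for $r=1$ follows from $CH^1=\Pic$. Assume $r\geq2$ and $c_r(E)=0$, and fix $\gamma\in\sN_E(X)$. By Proposition \ref{prop:exist}, every fiber of $X\to\Spec R$ has a splitting that induces $\gamma$.

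Suppose first that $R$ is a valuation ring with algebraically closed fraction field. If $R$ contains a field, apply Proposition \ref{prop:equal}. Otherwise let $p$ be the residue characteristic, and put $\mathfrak p=\sqrt{pR}$ and $\mathfrak q=\bigcap_np^nR$. The valuation rings $R_{\mathfrak q}$, $(R/\mathfrak q)_{\mathfrak p}$ and $R/\mathfrak p$ all have algebraically closed fraction fields. The first and third contain fields, so Proposition \ref{prop:equal} gives splittings over them that induce $\gamma$. The second has rank $1$, fraction field $k(\mathfrak q)$ of characteristic $0$, and residue field $k(\mathfrak p)$. Theorem \ref{thm:glue} gives a splitting over it that is homotopic to the other two over $k(\mathfrak q)$ and $k(\mathfrak p)$. Applying Lemma \ref{lem:milnor} first to $R/\mathfrak q$ and then to $R$ shows that $E$ splits.

In the remaining case of Theorem \ref{thm:A}, and in Theorem \ref{thm:B}, the ring $R$ is a Pr\"ufer domain of dimension $\leq1$ with admissible local rings. Let $K$ be its fraction field. Choose a splitting $\sigma$ on $X_K$ that induces $\gamma$; it is defined over $R[1/f]$ for some $f\neq0$. Let $\mathfrak m$ be a maximal ideal containing $f$. Then $\sigma$ extends up to homotopy over $R_{\mathfrak m}$, by Theorem \ref{thm:glue} if $\operatorname{char}K=0$ and by Proposition \ref{prop:equal} otherwise. Since $R_{\mathfrak m}[1/f]=K$, there are an element $g\notin\mathfrak m$ and a splitting over $R[1/g]$ that is homotopic to $\sigma$ over $R[1/fg]$.

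The space $\Spec R/fR$ is profinite. Partition it into finitely many open and closed subsets $Z_a$, each contained in one of the sets $D(g_a)$ just obtained. Put $U_a=D(g_a)\setminus\bigcup_{b\neq a}Z_b$. These quasi-compact open sets, together with $D(f)$, cover $\Spec R$. Moreover $U_a$ meets $D(f)\cup U_1\cup\dots\cup U_{a-1}$ exactly in $D(fg_a)$. So the sections of the sheaf $\sS_E$ over their preimages can be glued one at a time. Thus $\sS_E(X)$ is nonempty, and $E$ splits.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:number} and \ref{cor:v}]
The ring $\overline\Z$ is a Pr\"ufer domain of dimension $1$, and a splitting over it is defined over some $\mathcal O_{F'}$. This gives Corollary \ref{cor:number}.

For Corollary \ref{cor:v}, let $\Sigma$ be the set of isomorphism classes of finitely presented $S$-algebras over which $E$ splits. Suppose that no finite product of these is a $v$-cover. Then for each finite $J\subset\Sigma$ there is a map $S\to V_J$ that factors through no member of $J$, where $V_J$ is a valuation ring with algebraically closed fraction field. Take an ultrafilter that contains all the sets $\{J\mid S'\in J\}$, for $S'\in\Sigma$. The ultraproduct $V$ of the $V_J$ is again a valuation ring with algebraically closed fraction field. By Theorem \ref{thm:A}, $E$ splits over $V$, so $S\to V$ factors through some $S'\in\Sigma$. As $S'$ is finitely presented, $S\to V_J$ factors through $S'$ for almost all $J$. This is a contradiction.
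\end{proof}

\begin{ex}\label{ex:fibers}
Let $p$ be a prime, and let $C=\Spec\overline\Z[x,y]/(py-x(x-1))$. This scheme is smooth, and each of its fibers is an affine line or a disjoint union of two. The invertible ideal $L=(p,x)$ is therefore trivial on every fiber. It is not principal: a generator would be a unit on the generic fiber, hence a constant, and a constant cannot vanish on just one component of a fiber.

Let $J$ be the complement of the diagonal in $\mathbb P^1\times\mathbb P^1$. It is affine, and it is an affine line bundle over $\mathbb P^1$. On $X=C\times J$, which has relative dimension $3$, the bundle $E=L\oplus\mathcal O(1)$ splits on every fiber. However, $c_2(E)=c_1(L)c_1(\mathcal O(1))\neq0$ by the projective bundle formula, so $E$ does not split.
\end{ex}

\end{document}
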